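# Trivial zeros of arbitrary order for the symmetric square of a Hilbert modular form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the leading term formula of the trivial zero conjecture for the symmetric square (adjoint) $p$-adic $L$-function of every nearly ordinary Hilbert cusp form of cohomological weight. The totally real field, the prime $p$, the level and the character are arbitrary. We also treat non-ordinary forms of small slope. The formula concerns the derivative whose order is the number of primes above $p$. Two trace formulas reduce it to the Gross–Stark conjecture, proved by Dasgupta, Kakde and Ventullo.

## 1. Introduction

Let $F$ be a totally real field of degree $d$, let $P$ be its set of primes above $p$, and put $e=|P|$. The adjoint $p$-adic $L$-function of a Hilbert eigenform should have trivial zeros of order $e$ at $s=0$ and $s=1$. Greenberg [Gr] and Benois [Be] conjecture that the leading coefficient is an $\mathcal L$-invariant times the complex $L$-value.

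### 1.1. Previous results

* For $F=\mathbb Q$, Rosso [R1, R2], extending unpublished work of Greenberg and Tilouine, proved the formula for forms of trivial character and squarefree conductor $Np$. If $p=2$ he requires weight $2$.
* For $F=\mathbb Q$, Dasgupta [Da] proved it for ordinary forms by factoring a $p$-adic Rankin $L$-series. Arlandini and Loeffler [AL] extended that factorisation to non-ordinary forms.
* Barrera Salazar, Graham and Williams [BGW] treated $\mathrm{GL}_3/\mathbb Q$. This removes Rosso's conditions on conductor and character in weight $2$.
* For general $F$, Rosso [R3] proved the formula when $p\ge3$, $e=1$, the weight is parallel $2$ and the form is Steinberg at $p$, under conditions on the conductor. He obtained examples with $e>1$ by base change.

Apart from such examples, these results concern first derivatives. Rosso explains in [R1, §2] why the Greenberg–Stevens method does not reach higher ones.

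### 1.2. Statement

Fix $\mathbb C\cong\mathbb C_p$ and write $\|\cdot\|$ for the absolute value of $\mathbb C_p$. Each real place $\tau$ determines a prime $\mathfrak p\in P$; we write $\tau\mid\mathfrak p$. Let $q_v$ be the norm of a finite place $v$, and write $q_\mathfrak p=p^{\deg\mathfrak p}$. Tate's factors $\gamma(s,\cdot)$ are taken for the standard additive character $\psi$, with $\psi_\tau(x)=e^{2\pi ix}$. We use self-dual measures $dx$ and put $d^\times x=dx/|x|$. The symbol $L^p$ omits the places above $p\infty$.

Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$ whose central character $\omega$ has finite order. Assume that $\pi_\tau$ is the discrete series $D_{k_\tau}$, with all $k_\tau\ge2$ of the same parity. Put $k_0=\min k_\tau$.

For each $\mathfrak p\in P$ we fix a *refinement*: an embedding $\pi_\mathfrak p\subset \mathrm{Ind}(\mu_\mathfrak p,\mu'_\mathfrak p)$. Put $\delta_\mathfrak p=\mu_\mathfrak p/\mu'_\mathfrak p$. Thus $\pi_\mathfrak p$ is an irreducible principal series, or it is special and $\delta_\mathfrak p=|\cdot|$. Put
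$$h=\sum_{\mathfrak p}\Big(\operatorname{ord}_p\delta_\mathfrak p(p)+\sum_{\tau\mid\mathfrak p}(k_\tau-1)\Big).$$
Each summand is non-negative, by integrality of Hecke eigenvalues. Nearly ordinary means $h=0$. Over $\mathbb Q$ we have $h=2\operatorname{ord}_pa_p$.

The Coates–Perrin-Riou modification of the adjoint $L$-function is
$$\Lambda(s,\chi)=\mathcal E_1(s,\chi)\,\mathcal E_2(s,\chi)\,L^p(s,\operatorname{Ad}\pi\otimes\chi),$$
$$\mathcal E_1=\Big(\frac{2\Gamma(s)}{(2\pi i)^s}\Big)^d\prod_\mathfrak p\gamma(s,\chi_\mathfrak p)^{-1},\qquad 
\mathcal E_2=\prod_\tau\frac{\Gamma(s+k_\tau-1)}{(2\pi i)^s}\prod_\mathfrak p\gamma(s,\chi_\mathfrak p\delta_\mathfrak p)^{-1}.$$
No Euler factor away from $p$ is removed. We suppress the period, which would divide both sides of every formula.

Let $\Gamma_F\subset1+2p\mathbb Z_p$ be the closed group generated by the $\langle q_v\rangle$, $v\nmid p$, and let $u$ be a generator. Its characters $\theta$ form the open unit disc, with coordinate $T=\theta(u)-1$. We write $\theta(x)$ for $\theta(\langle x\rangle)$. Let $\|\cdot\|_m$ be the sup norm on $\|T\|\le p^{-1/p^m}$. An analytic function $G$ *has order $h$* if $\|G\|_m=O(p^{hm})$. Put $\Delta(\theta)=\theta(u)^2-u^2$.

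For a character $\varepsilon$ of $\Gamma_F$ of finite order and an integer $r\geq 1$, put $\theta_{\varepsilon,r}(z)=\varepsilon(z)z^{1-r}$. Let $\chi_{\varepsilon,r}$ be the finite order Hecke character, unramified outside $p\infty$, with
$$\chi_{\varepsilon,r}(\varpi_v)q_v^{1-r}=\theta_{\varepsilon,r}(q_v).$$
Its real components are $\mathrm{sgn}^{r-1}$.

**Theorem A.** *Suppose $h<k_0-1$. There is a unique $L_p$ such that $\Delta L_p$ is analytic of order $h$ and*
$$L_p(\theta_{\varepsilon,r})=\Lambda(r,\chi_{\varepsilon,r})\qquad\text{for }1\le r<k_0,\ (\varepsilon^2,r)\ne(1,1).$$

Such functions were constructed by Schmidt, Hida and Dąbrowski–Delbourgo over $\mathbb Q$, and by Wu and Rosso for ordinary Hilbert forms; see [R2, R3]. We need a different construction.

Write $L_p(s)$ for the value at $z\mapsto z^{1-s}$. Put
$$\Lambda^*=\lim_{s\to1}\frac{\Lambda(s,1)}{(1-p^{s-1})^e}\neq0,\qquad 
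\mathcal L(\pi)=\prod_\mathfrak p\frac{-2}{\deg\mathfrak p}\cdot\det\Big(\frac{\partial\log a_\mathfrak p}{\partial k_\mathfrak q}\Big)_{\mathfrak p,\mathfrak q\in P}.$$
Here $a_\mathfrak p$ is the $U_\mathfrak p$-eigenvalue in the family through $\pi$ with fixed central character, and $\partial/\partial k_\mathfrak q$ moves all $k_\tau$ with $\tau\mid\mathfrak q$ together. The precise definition is in §§6–7.

This Jacobian is the usual expression for the Greenberg–Benois invariant, and it is the one used in [R1]. See [H2, HJ] for its identification with the cohomological definition, under the hypotheses made there. We do not use that identification.

**Theorem B.** *Assume one of the following.*

*(a) $h<k_0-1$, and either $d$ is even or $\pi_{v_0}$ is a discrete series for some finite $v_0\nmid p$.*

*(b) $2h<k_0-1$. This holds for every nearly ordinary $\pi$.*

*Then*
$$\boxed{\,L_p(s)=\mathcal L(\pi)\,\Lambda^*\,(s-1)^e+O\big((s-1)^{e+1}\big).\,}$$

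**Corollary C.** *Keep these assumptions and put $\Lambda^-(s,\chi)=\mathcal E_2(s,\chi)L^p(s,\operatorname{Ad}\pi\otimes\chi)$. Let $L_p^-$ be the function interpolating $\Lambda^-(1-r,\chi_{\varepsilon,r}^{-1})$ at $\theta_{\varepsilon,r}^{-1}$. Its value at $z\mapsto z^{-s}$ is*
$$L_p^-(s)=\mathcal L(\pi)\lim_{t\to0}\frac{\Lambda^-(t,1)}{(p^{-t}-1)^e}\cdot s^e+O(s^{e+1}).$$

**Corollary D.** *Suppose $p$ is odd and splits completely in $F$. Let $\pi$ come from an elliptic curve with multiplicative reduction at every $\mathfrak p\in P$, with Tate periods $Q_\mathfrak p$. Then $L_p(s)$ vanishes at $s=1$ to order exactly $d$, and*
$$\mathcal L(\pi)=\prod_\mathfrak p\frac{\log_pQ_\mathfrak p}{\operatorname{ord}_pQ_\mathfrak p}.$$

The main novelty is that $e$ is arbitrary. For $F\ne\mathbb Q$, the cases of good reduction and of higher weight are new even when $e=1$.

For a form over $\mathbb Q$ of weight $k$ that is Steinberg at $p$, we have $h=k-2$. Corollary C then becomes Rosso's formula
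$$(L_p^-)'(0)=\mathcal L(\pi)\,\Gamma(k-1)\,L(0,\operatorname{Ad}\pi).$$
We obtain it for every $k$, every $p$ including $2$, and every level and character, provided $k=2$ or some $\pi_\ell$ with $\ell\neq p$ is a discrete series. The only case of [R1] not recovered is $N=1$, $k>2$. As in [R1], we do not prove $\mathcal L(\pi)\ne0$ in general.

### 1.3. Method

Zagier's extension of the trace formula [Z], in the adelic form of Jacquet and Zagier [JZ] (see also [ST]), writes adjoint $L$-values as sums of $L$-values of quadratic characters. We insert a high power of $U_p$. Then only CM extensions split at $p$ occur, and $L_p$ becomes a limit of combinations of Deligne–Ribet $L$-functions. Each of these has a trivial zero of order at least $e$.

The Gross–Stark formula turns the coefficient of $(s-1)^e$ into a sum of Gross regulators. In §6 we identify this sum with a trace of $dU_{\mathfrak p_1}\wedge\dots\wedge dU_{\mathfrak p_e}$ on overconvergent quaternionic forms. Its spectral side is the Jacobian.

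## 2. Preliminaries

Assume $h<k_0-1$ from now on. Fix uniformisers $\varpi_\mathfrak p$ and put $\beta_\mathfrak p=\delta_\mathfrak p(\varpi_\mathfrak p)^{-1}$. The bound on $h$ gives $\|\beta_\mathfrak p\|<1$. Unitarity gives $|\delta_\mathfrak p|=|\cdot|^t$ with $-1<t\le1$. Hence $\gamma(1,\delta_\mathfrak p)\ne0,\infty$.

For case (b) we carry along a twist $\nu$. Either $\nu=1$, or $\nu$ is the character of a totally real quadratic extension $F'/F$ with two properties: every $\mathfrak p\in P$ is inert, and some finite place $v_1$ where $\pi$ is unramified is ramified.

Given $(\varepsilon,r)$, write $\theta=\theta_{\varepsilon,r}$ and $\chi=\nu\chi_{\varepsilon,r}$. Call $(\varepsilon,r)$ *admissible* if $1\le r<k_0$ and either $(\varepsilon^2,r)\ne(1,1)$, or $\nu\ne1$ and $\varepsilon=1$.

Let $E/F$ be a CM extension split at all $\mathfrak p\in P$, with character $\eta$. Choose embeddings $E\hookrightarrow F_\mathfrak p$. Let $v_\mathfrak p$ be the valuation of $F_\mathfrak p$, and put $\ell_\mathfrak p=\log_p\circ N_{F_\mathfrak p/\mathbb Q_p}$, with $\log_pp=0$. For a basis $x_1,\dots,x_e$ of the minus part of $\mathcal O_E[1/p]^\times\otimes\mathbb Q$, put
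$$\mathcal L(\eta)=\frac{\det(\ell_\mathfrak p(x_j))}{\det(v_\mathfrak p(x_j))\prod_\mathfrak p\deg\mathfrak p}.$$

**Lemma 1.** *There is $Z_\eta$ with $\Delta Z_\eta\in\mathcal O_{\mathbb C_p}[[T]]$ and $Z_\eta(\theta)=\mathcal E_1(r,\chi)L^p(r,\chi\eta)$ for all $(\varepsilon,r)$. If $\nu=1$, then*
$$Z_\eta(s)=\mathcal L(\eta)\,\mathcal E_1^*\,L^p(1,\eta)\,(s-1)^e+O((s-1)^{e+1}),\qquad \mathcal E_1^*=\lim_{s\to1}\frac{\mathcal E_1(s,1)}{(1-p^{s-1})^e}.$$

*Proof.* We have $\gamma(r,\mathrm{sgn}^r)^{-1}=2\Gamma(r)(2\pi i)^{-r}$. So the functional equation gives
$$\mathcal E_1(r,\chi)L^p(r,\chi\eta)=c\,\theta(N\mathfrak c)\,L^p(1-r,\chi^{-1}\eta).$$
Here $\mathfrak c$ is an ideal prime to $p$, and $c=\prod_{v\nmid p\infty}\epsilon(1,\nu_v\eta_v)$ is a $p$-adic unit.

By Deligne–Ribet [DR], the last $L$-value is interpolated by an integral power series, except that there is a simple pole if the product $\varepsilon_0$ of $\nu\eta$ and the Teichmüller character factors through $\Gamma_F$. In that case $\varepsilon_0^2=1$ and the denominator is $\theta(u)-\varepsilon_0(u)u$, which divides $\Delta$.

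For $\nu=1$, the Deligne–Ribet function vanishes to order at least $e$ at our point $s=1$ [CD, Sp]. The Gross–Stark formula [DKV, Theorem 1], valid for all $p$, says that its coefficient of $(s-1)^e$ is $\mathcal L(\eta)L(0,\eta)\prod\deg\mathfrak p$. The functional equation near $s=1$ gives $cL(0,\eta)\prod\deg\mathfrak p=\mathcal E_1^*L^p(1,\eta)$. ∎

The next lemma is the argument of Amice–Vélu and Višik. Put $\mathcal X_m=\{\theta_{\varepsilon,r}:\varepsilon^{p^m}=1,\ 1\le r<k_0\}$.

**Lemma 2.** *Let $G_m$ be analytic on the open disc. Suppose $\|G_m\|_m=O(p^{hm})$ and $G_{m+1}=G_m$ on $\mathcal X_m\setminus\mathcal X_1$. Then $G_m$ converges in every $\|\cdot\|_j$ to a function of order $h$. A function of order $h$ vanishing on every $\mathcal X_m\setminus\mathcal X_1$ is zero.*

*Proof.* The norms are multiplicative, and $\|(1+T)^{p^m}-1\|_j=p^{j-m-1}$ for $j\le m$. Suppose $H$ vanishes on $\mathcal X_m\setminus\mathcal X_1$. Dividing by the polynomial with these zeros gives
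$$\|H\|_j\le Cp^{-(m-j)(k_0-1)}\|H\|_m\qquad(1\le j\le m),$$
with $C$ independent of $H,j,m$. Both claims follow from $h<k_0-1$. ∎

## 3. Local computations

Let $G=\mathrm{GL}_2$, and let a bar denote the quotient by the centre. Put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad [y]=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The non-triangular matrices of trace $1$ and determinant $\xi$ are
$$\gamma_\xi(a,c)=\begin{pmatrix}a&(a-a^2-\xi)/c\\c&1-a\end{pmatrix}=c\,n\Big(\frac ac\Big)\Big[\frac\xi{c^2}\Big]w_0\,n\Big(\frac{1-a}c\Big).\tag{1}$$
With $\gamma_\xi=\gamma_\xi(0,1)$ and $g=n(x)[y]$, we have $g^{-1}\gamma_\xi g=\gamma_\xi(-x,y)$.

Test functions $f$ on $G(F_v)$ are smooth and finite under the maximal compact subgroup on both sides. They transform under the centre by $\omega_v^{-1}$ and have compact support modulo it.

Realise a unitary generic representation $\sigma$ with central character $\omega_v$ in its Kirillov model, whose inner product is that of $L^2(F_v^\times)$. For a quasi-character $\kappa$, put
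$$O(\xi,f,\kappa)=\iint f(\gamma_\xi(a,c))\kappa(c)\,da\,d^\times c,\qquad J(\sigma,f,\kappa)=\sum_W\int\kappa\cdot\sigma(f)W\cdot\overline W\,d^\times y,$$
where $W$ runs over an orthonormal basis. For $\xi\ne\frac14$ and $\kappa=\chi_v|\cdot|^{s-1}$, both are holomorphic on $\operatorname{Re}s\ge1$. For $\kappa=1$ they are an orbital integral and $\operatorname{Tr}\sigma(f)$.

### 3.1. Real places

Let $1\le r<k$. The monic multiple of the Gegenbauer polynomial $C^{(r)}_{k-1-r}(t/2)$ is $P_r(t)=t^{k-1-r}Q_{k,r}(t^{-2})$, where
$$Q_{k,r}(\xi)=\sum_{0\le j\le (k-2)/2}\frac{(k-1-r)(k-2-r)\cdots(k-2j-r)}{j!\,(k-2)(k-3)\cdots(k-1-j)}(-\xi)^j.\tag{2}$$
In particular $P_1(2\cos\phi)=\sin((k-1)\phi)/\sin\phi$.

Let $X=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in\mathfrak{sl}_2$. Call $f$ *$r$-adapted with constant $c_f$* if $\operatorname{Tr}\sigma(X^{r-1}*f)$ equals $c_f$ for $\sigma=D_k$ and vanishes for all other unitary generic $\sigma$.

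A $1$-adapted function with constant $1$ is a pseudo-coefficient. These exist [ClD]. Their regular hyperbolic orbital integrals vanish. Their orbital integral at an elliptic element of determinant $1$ and trace $t$ is $-P_1(t)$, when the torus has volume $1$ modulo the centre.

**Lemma 3.** *There is an $r$-adapted $f$ with $c_f=1$. For any $r$-adapted $f$:*

*(i) $J(\sigma,f,y^{r-1})$ equals $c_f(2\pi i)^{1-r}$ for $\sigma=D_k$ and vanishes otherwise.*

*(ii) $O(\xi,f,y^{r-1})$ vanishes for $\xi<\frac14$. For $\xi>\frac14$ it equals*
$$c_f\,C_\infty\frac{\Gamma(k)}{\Gamma(k+r-1)}\,\xi^{1-k/2}(4\xi-1)^{r-1/2}Q_{k,r}(\xi),$$
*where $C_\infty\neq0$ depends only on the Haar measure.*

*Proof.* Let $\mathcal I$ be the two-sided ideal of $U(\mathfrak{sl}_2)$ generated by $X^{r-1}$. It contains the $(r-1)$-th power of every nilpotent element. Since $\mathfrak{sl}_2$ has a basis of nilpotent elements, $U/\mathcal I$ is finite-dimensional. It is therefore a sum of simple modules of dimension less than $r$.

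Normalise the Casimir element $\Omega$ to act by $j^2$ in dimension $j$. Then $z=\prod_{1\le j<r}(\Omega-j^2)$ lies in $\mathcal I$; write $z=\sum a_iX^{r-1}b_i$. On $D_k$ we have $\Omega=(k-1)^2$, so $z(D_k)\ne0$. If $f_0$ is a pseudo-coefficient, cyclicity of the trace shows that $z(D_k)^{-1}\sum b_i*f_0*a_i$ is $r$-adapted with constant $1$.

Part (i) holds because $X$ acts in the Kirillov model by $2\pi iy$.

For (ii), let $I^\pm(t)$ be the integral of $f\,c^{r-1}da\,d^\times c$ over the matrices of trace $t$ and determinant $\pm1$. It has compact support in $t$. Since $\operatorname{tr}(n(x)g)=\operatorname{tr}g+xc$, integration by parts shows that the distribution $(-\partial_t)^{r-1}I^\pm$ is the integral of $(X^{r-1}*f)\,da\,d^\times c$ over the same fibres. Hence
$$(-\partial_t)^{r-1}I^-=0,\qquad(-\partial_t)^{r-1}I^+=c_fC_\infty(4-t^2)_+^{1/2}P_1(t).$$
Each equation has at most one compactly supported solution. Rodrigues' formula reads
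$$(4-t^2)^{r-1/2}P_r(t)=\frac{(k+r-2)!}{(2k-3)!}(-\partial_t)^{k-1-r}(4-t^2)^{k-3/2}.$$
So $I^-=0$ and $I^+=c_fC_\infty\frac{\Gamma(k)}{\Gamma(k+r-1)}(4-t^2)_+^{r-1/2}P_r(t)$. Finally, $O(\pm t^{-2},f,y^{r-1})=t^{-r}I^\pm(t)$ for $t>0$. ∎

### 3.2. Places above $p$

Fix $l\ge1$ such that all $\mu_\mathfrak p,\mu'_\mathfrak p$ are trivial on $1+p^l\mathcal O_\mathfrak p$. We drop the index $\mathfrak p$. Let $I\subset G(\mathcal O)$ be the group of matrices that are upper triangular modulo $p^l$.

Put $\alpha_0=-\beta/(1-\beta)$ and $\alpha_1=1/(1-\beta)$, and put $\alpha_i=0$ for other $i$. Thus $\sum\alpha_i=1$ and $\sum\alpha_i\beta^i=0$. Define
$$\varphi_N(\xi)=\operatorname{vol}(\mathcal O^\times)^{-1}\,\alpha_{v(\xi/p^N)}\,|\xi|^{1/2}\mu(\xi)^{-1}.$$
Let $\kappa=\chi_\mathfrak p|\cdot|^{r-1}$ be trivial on $1+\mathfrak a$, where $\mathfrak a=p^j\mathcal O$ and $j\ge l$. Define a test function by
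$$f(z\gamma_\xi(a,c))=\omega(z)^{-1}\varphi_N(\xi)\,\kappa(c)^{-1}\frac{1_\mathfrak a(a)\,1_{\mathcal O^\times}(c)}{\operatorname{vol}(\mathfrak a)\operatorname{vol}(\mathcal O^\times)},$$
and by $0$ elsewhere. We use the Haar measure $|\xi|^{-1}d^\times\xi\,da\,d^\times c$ on $\bar G(F_\mathfrak p)$.

**Lemma 4.** *There is $N_1\geq 0$, independent of $\kappa$ and $j$, such that for $N\ge2j+N_1$:*

*(i) $O(\xi,f,\kappa)=\varphi_N(\xi)$.*

*(ii) Any smooth representation with central character $\omega$ on which $f$ acts non-trivially has an $I$-eigenvector with character $\mu\otimes\mu'$.*

*(iii) $J(\pi_\mathfrak p,f,\kappa)=\kappa(-1)\,\gamma(1,\delta)/\gamma(1,\kappa\delta)$.*

*Proof.* Part (i) is immediate. In (1), substitute $x=a/c$, $y=\xi/c^2$ and $t=(1-a)/c$. For any smooth $\sigma$ this gives
$$\sigma(f)=e_\mathfrak a\circ A\circ\sigma(w_0)\circ C.$$
Here $e_\mathfrak a$ is the average of $\sigma(n(x))$ over $\mathfrak a$, the operator $C$ is the average of $(\kappa\delta)(t)\sigma(n(t))$ over $\mathcal O^\times$, and
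$$A=\int\varphi_N(y)|y|^{-1}\sigma([y])\,d^\times y.$$

(ii) The image of $C$ is fixed by $n(\mathfrak a)$. So the image of $A\sigma(w_0)C$ is fixed by the lower unipotent matrices with entry in $p^{j-N}\mathcal O\supset p^{l-j}\mathcal O$. The diagonal units act on it by $\mu\otimes\mu'$. By the Iwahori factorisation, $e_\mathfrak a$ sends it to eigenvectors for $[p^j]I[p^j]^{-1}$.

(iii) In the Kirillov model, $C$ is multiplication by the Fourier transform $g$ of $\kappa\delta1_{\mathcal O^\times}/\operatorname{vol}(\mathcal O^\times)$. On the support of $g$ we have $e_\mathfrak a=1$ and $v(y)\ge-v(p^j)-O(1)$.

We compute the trace $J$ in the basis of $L^2(F_\mathfrak p^\times)$ formed by characters on the shells $y_0\mathcal O^\times$. Because of $A$, only the character $\kappa\mu$ contributes. The operator $C$ sends $\kappa\mu1_{y_0\mathcal O^\times}$ to $(g\kappa\delta)(y_0)W$, where $W=\mu'1_{y_0\mathcal O^\times}$.

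Expand
$$\gamma(s,\pi_\mathfrak p\otimes\mu'^{-1})=\gamma(s,\delta)\gamma(s,1)=\sum_ib_iY^i,\qquad Y=q^{s-1}.$$
The local functional equation [JL, Theorem 2.18] gives
$$(\pi(w_0)W)(y)=\omega(-1)\,\mu(y)\,|yy_0|^{1/2}\,b_{v(yy_0)}.$$
Away from $0$, the rational function $\sum b_iY^i$ has at most simple poles, at $Y=1$ and $Y=\beta^{-1}$. Hence, for large $i$ and some constant $c'$,
$$b_i=\operatorname{vol}(\mathcal O^\times)\gamma(1,\delta)+c'\beta^i.$$
If $N_1$ is large, this applies to all $i\geq v(p^Ny_0^2)$ whenever $g(y_0)\ne0$. By the choice of the $\alpha_i$,
$$(A\pi(w_0)W)(y_0)=\omega(-1)\,\mu(y_0)\,|y_0|\operatorname{vol}(\mathcal O^\times)\gamma(1,\delta).$$
Summing over the shells gives $J=\omega(-1)\gamma(1,\delta)\int g\,\kappa\delta\,|y|\,d^\times y$. By Tate's functional equation, the integral is $(\kappa\delta)(-1)/\gamma(1,\kappa\delta)$. Finally $\delta(-1)=\omega(-1)$. ∎

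## 4. A Jacquet–Zagier identity

Let $S$ be a non-empty finite set of finite places prime to $p$, containing those at which $\pi$, $\nu$ or $\psi$ is ramified. A *tame datum* consists of test functions $f_v$ and Schwartz functions $\Phi_v$ on $F_v^2$, for $v\in S$. If $\nu\ne1$, we require $f_{v_1}$ to be right $G(\mathcal O_{v_1})$-invariant.

Let $\mathcal R$ be the ring of finite sums $\sum c_\mathfrak b\theta(N\mathfrak b)$ over fractional ideals $\mathfrak b$ prime to $p$. For $\xi\in F^\times\setminus\{\frac14\}$, let $\eta_\xi$ be the character of $E_\xi=F[x]/(x^2-x+\xi)$. If $4\xi-1$ is totally positive, put
$$u_N(\xi)=C_\infty^d\prod_\mathfrak p\varphi_{N,\mathfrak p}(\xi)\prod_\tau\xi_\tau^{1-k_\tau/2}(4\xi_\tau-1)^{1/2},\qquad Q_r(\xi)=\prod_\tau Q_{k_\tau,r}(\xi_\tau).$$
Otherwise put $u_N(\xi)=0$. If $u_N(\xi)\ne0$, then $E_\xi$ is CM, and it is split at $p$ by Hensel's lemma.

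If $\varepsilon^{p^m}=1$, we can take $j=m+O(1)$ in Lemma 4. From now on $N=2m+N_0$, with $N_0$ fixed and large.

**Proposition 5.** *Fix a tame datum. There are a spherical Hecke function $f^S$ away from $S\cup P$, acting as $1$ on $\pi$, and elements $R_\pi,R_\xi\in\mathcal R$ such that, for every admissible $(\varepsilon,r)$ with $\varepsilon^{p^m}=1$,*
$$\frac{\mathcal E_2(r,\chi)}{\mathcal E_2(1,1)}L^p(r,\operatorname{Ad}\pi\otimes\chi)R_\pi(\theta)=\sum_\xi u_N(\xi)\,N_{F/\mathbb Q}(1-4\xi)^{r-1}Q_r(\xi)R_\xi(\theta)L^p(r,\chi\eta_\xi).\tag{3}$$
*Moreover:*

*(i) For each $N$, only finitely many $u_N(\xi)R_\xi$ are non-zero.*

*(ii) The coefficients of $R_\xi$ are $p$-adically bounded, uniformly in $\xi$.*

*(iii) As the datum varies, the $R_\pi$ generate the unit ideal of $\mathcal R$.*

*(iv) We may require $f^S$ to kill any given finite set of other cuspidal or one-dimensional automorphic representations.*

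*Proof.* Let $f$ be the product of the $f_v$ for $v\in S$, a spherical function away from $S\cup P$, and the functions of Lemmas 3 and 4.

*Step 1: removing the non-cuspidal spectrum.* We use an idea of Lindenstrauss and Venkatesh [LV]. Suppose $f$ acts non-trivially on $\mathrm{Ind}(\chi_1,\omega\chi_1^{-1})$, where $\chi_1$ is a Hecke quasi-character. By Lemma 4(ii), the conductors of $\chi_1$ and $\omega$ divide an ideal $\mathfrak n$ independent of $\varepsilon,r,m$.

Choose a prime $\mathfrak l=(x)$ outside $S\cup P$, with $x$ totally positive and $x\equiv1\bmod\mathfrak n$. If $\chi_{1,\tau}(y)=y^{\varsigma_\tau}$ for $y>0$, then the unitarily normalised operator $T_\mathfrak l$ acts by $x^\varsigma+x^{-\varsigma}$, where $x^\varsigma=\prod x_\tau^{\varsigma_\tau}$. Consider
$$\mathfrak m=\prod_{\varsigma'=(\pm\varsigma_\tau)_\tau}\big(T_\mathfrak l-x^{\varsigma'}-x^{-\varsigma'}\big).$$
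This is a polynomial in $T_\mathfrak l$ whose coefficients are combinations of products $\prod_\tau\cosh(c_\tau\varsigma_\tau)$. By Arthur's multiplier theorem [Ar], there is a test function $f'$ which acts as $\mathfrak mf$ on representations of infinitesimal character $(\pm\varsigma_\tau)_\tau$. It kills every $\mathrm{Ind}(\chi_1,\omega\chi_1^{-1})$.

On $\pi$ we have $\varsigma_\tau=(k_\tau-1)/2$, and we can arrange that $\mathfrak m(\pi)\ne0$. Indeed, a factor with $\varsigma'$ parallel is non-zero because $|T_\mathfrak l(\pi)|<q_\mathfrak l^{1/2}+q_\mathfrak l^{-1/2}$. The other factors become non-zero after we multiply $x$ by a suitable unit, by Dirichlet's unit theorem.

The function $f'$ is a finite sum of pure tensors with $r$-adapted real components and unchanged components at $p$. By Lemma 3, passing from $f$ to $f'$ affects the values at $s=r$ below in the same way as applying the fixed Hecke operator $\mathfrak m(\pi_\infty)$. We include that operator in $f^S$.

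*Step 2: the integral.* Put $\kappa=\chi|\cdot|^{s-1}$. Let $E(g,s)$ be the Eisenstein series of a section $\Psi=\otimes\Psi_v$ on $\bar G(\mathbb A)$ satisfying $\Psi(n(x)[y]g)=\kappa(y)|y|\Psi(g)$.

For $v\nmid p\infty$ take
$$\Psi_v(g)=\kappa(\det g)|\det g|\int\Phi_v((0,t)g)\,\kappa(t)^2|t|^2d^\times t,$$
with $\Phi_v=1_{\mathcal O_v^2}$ outside $S$. At these places we rescale the measures so that maximal compact subgroups have volume $1$.

For $v\mid p\infty$, let $K_v$ be the maximal compact subgroup. Choose a $K_v$-finite function $a$ on $K_v$ with $\int a(k)f_v(k^{-1}gk)\,dk=f_v(g)$ for all the components in use. Let $\Psi_v(g)\,dg$ be the image of $\kappa(y)a(k)\,dx\,d^\times y\,dk$ under $g=n(x)[y]k$. With this choice, the local integrals below at $v\mid p\infty$ are exactly $O$ and $J$.

By Step 1, the kernel $K(x,y)=\sum_{\gamma\in\bar G(F)}f'(x^{-1}\gamma y)$ is cuspidal. Let $\bar B_0$ be the upper triangular subgroup of $\bar G$. For $\operatorname{Re}s>1$,
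$$I(s):=\int_{\bar G(F)\backslash\bar G(\mathbb A)}K(g,g)E(g,s)\,dg=\int_{\bar B_0(F)\backslash\bar G(\mathbb A)}K(g,g)\Psi(g)\,dg.$$

*Step 3: the geometric side.* The support at $p$ consists of elements whose eigenvalues have distinct absolute values. So every contributing $\gamma$ has non-zero trace, which we normalise to be $1$. Only finitely many determinants $\xi$ occur, because $\xi^{-1}=\operatorname{tr}^2/\det$ lies in a compact subset of $\mathbb A$.

The group $\bar B_0(F)$ permutes the $\gamma_\xi(a,c)$ simply transitively. So the terms $\gamma\notin\bar B_0(F)$ give $\sum_\xi I_\xi(s)$, where
$$I_\xi(s)=\int_{\bar G(\mathbb A)}f'(g^{-1}\gamma_\xi g)\Psi(g)\,dg.$$
For a pure tensor, the factor at $v\nmid p\infty$ is
$$\int_{G(F_v)}f_v(g^{-1}\gamma_\xi g)\,\Phi_v((0,1)g)\,\kappa(\det g)|\det g|\,dg.\tag{4}$$
The first factor of the integrand has compact support modulo $E_{\xi,v}^\times$. The map $t\mapsto(0,1)t$ identifies $E_{\xi,v}$ with $F_v^2$. So (4) is a finite sum of Tate integrals for $E_{\xi,v}$. It equals $L_v(s,\chi)L_v(s,\chi\eta_\xi)$ times a Laurent polynomial in $(\kappa/\nu)(\varpi_v)$, and this polynomial is $1$ for almost all $v$.

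In particular $I_\xi(s)$ converges absolutely for $\operatorname{Re}s>1$. At $s=r$ the variable $(\kappa/\nu)(\varpi_v)$ is $\theta(q_v)$. We define $R_\xi$ to be the product of these polynomials.

Consider the part of (4) with $v(\det g)=i$. Its integrand has compact support and is right invariant under an open subgroup independent of $\xi$ and $i$. Apart from the factor $(\kappa/\nu)(\varpi_v)^iq_v^{-i}$, its values lie in a fixed finite set. Outside a fixed finite set of places, the subgroup is $G(\mathcal O_v)$ and the values are $0$ or roots of unity. Since $q_v$ is a $p$-adic unit, (ii) follows.

The terms $\gamma\in\bar B_0(F)$ contribute zero. To see this, put
$$H(y)=\int_\mathbb Af'(g^{-1}[y]n(x)g)\,dx,$$
a smooth compactly supported function on $\mathbb A^\times$. Its Mellin transforms at Hecke characters are multiples of values of the kernels of $f'$ on induced representations, so they vanish. Hence $\sum_{y\in F^\times}H(y)=0$. The terms with $y=1$ vanish by the support condition at $p$. So this sum is the constant term of $\sum_{\gamma\in\bar B_0(F)}f'(g^{-1}\gamma g)$. The integral of the latter against $\Psi$ converges absolutely, being a difference of absolutely convergent integrals, and therefore vanishes.

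For admissible $(\varepsilon,r)$, the product $L^p(s,\chi)L^p(s,\chi\eta_\xi)$ is holomorphic at $s=r$. When $\chi=\nu\ne1$, this uses that $\eta_\xi$ is trivial at $p$ and $\nu$ is not. Lemmas 3 and 4 now give
$$I(r)=L^p(r,\chi)\prod_\tau\frac{\Gamma(k_\tau)}{\Gamma(k_\tau+r-1)}\sum_\xi u_N(\xi)N_{F/\mathbb Q}(4\xi-1)^{r-1}Q_r(\xi)R_\xi(\theta)L^p(r,\chi\eta_\xi).$$

*Step 4: the spectral side.* We have $I(s)=\sum_\sigma I_\sigma(s)$, summed over cuspidal $\sigma$. The spectral expansion of $K$ converges absolutely with rapid decay, so this sum converges locally uniformly away from the poles of $E$. For a pure tensor, Rankin–Selberg theory [J] gives
$$I_\sigma(s)=R_\sigma\cdot L^p(s,\sigma\times\sigma^\vee\otimes\chi)\prod_{v\mid p\infty}J(\sigma_v,f_v,\kappa_v),$$
where $R_\sigma$ is a Laurent polynomial in the same variables.

A pole at $s=r$ requires $r=1$ and $\sigma\cong\sigma\otimes\chi$. If $\nu=1$, this is impossible because then $\chi^2\ne1$. If $\nu\ne1$, it is impossible because a contributing $\sigma$ is unramified at $v_1$. By the maximum principle, the sum also converges at $s=r$.

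At $s=r$, Lemmas 3(i) and 4(ii) leave only those $\sigma$ with $\sigma_\infty\cong\pi_\infty$ and bounded level. They form a fixed finite set. By strong multiplicity one, we can choose $f^S$ to kill all of them except $\pi$, and to satisfy (iv).

We have $L(s,\pi\times\pi^\vee\otimes\chi)=L(s,\chi)L(s,\operatorname{Ad}\pi\otimes\chi)$ [GJ], and $\prod_\mathfrak p\chi_\mathfrak p(-1)=(-1)^{d(r-1)}$. Hence
$$I(r)=R_\pi(\theta)L^p(r,\chi)L^p(r,\operatorname{Ad}\pi\otimes\chi)\,(-2\pi i)^{d(1-r)}\prod_\mathfrak p\frac{\gamma(1,\delta_\mathfrak p)}{\gamma(r,\chi_\mathfrak p\delta_\mathfrak p)}.$$
Compare this with Step 3 and cancel $L^p(r,\chi)\ne0$. This gives (3).

For (iii), note that $\pi_v(f_v)$ can be any rank one operator on smooth vectors. The local Rankin–Selberg integrals generate the fractional ideal of the local $L$-factor. By irreducibility and equivariance, they still generate it when the second vector is fixed. This accommodates the condition at $v_1$. ∎

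We also need the relation with the ordinary trace formula. Take $\nu=\varepsilon=1$ and $r=1$. Let $f$ be the product of $f^p=f_S\otimes f^S$ and the functions of Lemmas 3 and 4. For $E=E_\xi$ a CM field, put
$$t_N(\xi)=\operatorname{vol}(E^\times\mathbb A^\times\backslash\mathbb A_E^\times)\int_{\mathbb A_E^\times\backslash G(\mathbb A)}f(g^{-1}\gamma_\xi g)\,dg.$$

**Lemma 6.** *Suppose $\operatorname{Tr}\pi_v(f_v)=1$ and $\Phi_v=1_{\mathcal O_v^2}$ for all $v\in S$. Then $R_\pi(1)\ne0$ and*
$$u_N(\xi)Q_1(\xi)R_\xi(1)L^p(1,\eta_\xi)=R_\pi(1)L^p(1,\operatorname{Ad}\pi)\,t_N(\xi).$$

*Proof.* At $\kappa=1$, the local spectral integral at $v\in S$ is a non-zero multiple of $\operatorname{Tr}\pi_v(f_v)\int_{G(\mathcal O_v)}\Psi_v$. So $R_\pi(1)\ne0$.

Form $I_\pi(s)$ and $I_\xi(s)$ with $f$. They are the integrals of $E(g,s)$ against the $\pi$-part of the kernel and against the part indexed by the conjugacy class of $\gamma_\xi$. The first part is rapidly decreasing and the second has compact support. The residue of $E$ at $s=1$ is a constant, and $\operatorname{Tr}\pi(f)=1$. Hence $\operatorname{Res}I_\xi=t_N(\xi)\operatorname{Res}I_\pi$. Now insert the Euler products. ∎

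## 5. Proof of Theorem A

Put $r(\theta)=1-\log_p\theta(u)/\log_pu$, so that $r(\theta_{\varepsilon,r})=r$. Since (2) is a polynomial in $r$, we can define
$$G_m(\theta)=\mathcal E_2(1,1)\sum_\xi u_N(\xi)\,\theta\big(N_{F/\mathbb Q}(1-4\xi)\big)^{-1}Q_{r(\theta)}(\xi)\,R_\xi(\theta)\,Z_{\eta_\xi}(\theta).\tag{5}$$

If $u_N(\xi)\ne0$, then $v_\mathfrak p(\xi/p^N)\in\{0,1\}$ for all $\mathfrak p$. So $\varepsilon(N_{F/\mathbb Q}(1-4\xi))=1$ whenever $\varepsilon^{p^m}=1$. By (3) and Lemma 1,
$$G_m(\theta)=R_\pi(\theta)\Lambda(r,\chi)$$
at all admissible points of $\mathcal X_m$.

We now estimate each term of (5).

* Up to a bounded factor, $u_N(\xi)$ is $\big(\prod_\mathfrak p\mu_\mathfrak p(p)\prod_\tau p^{(k_\tau-1)/2}\big)^{-N}$. So $\|u_N(\xi)\|=O(p^{hN/2})=O(p^{hm})$.
* We have $\|r(\theta)\|_m=O(p^m)$ and $\|\xi_\tau\|\le p^{-2m}$. The coefficient of $\xi^j$ in (2) has degree $2j$ in $r$. So $\|Q_{r(\theta)}(\xi)\|_m=O(1)$.
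* The remaining factors, multiplied by $\Delta$, are uniformly bounded by Lemma 1 and Proposition 5(ii).

Therefore, uniformly in $\xi$,
$$\|\Delta\cdot(\text{term }\xi\text{ of }G_m)\|_m=O(p^{hm}).\tag{6}$$
By Lemma 2, $\Delta G_m$ converges to a function of order $h$. By Proposition 5(iii), an $\mathcal R$-linear combination of such limits gives a function $L_{p,\nu}$ which interpolates $\Lambda(r,\chi)$ at all admissible points, with $\Delta L_{p,\nu}$ of order $h$. It is unique by Lemma 2.

This proves Theorem A, with $L_p=L_{p,1}$. Uniqueness also shows that, for every tame datum,
$$G_m\longrightarrow R_\pi L_{p,\nu}.\tag{7}$$

## 6. A trace formula for the Jacobian

Assume (a), and take $\nu=1$. Let $B/F$ be the totally definite quaternion algebra that is ramified at no finite place if $d$ is even, and at $v_0$ alone if $d$ is odd. By Jacquet–Langlands [JL], $\pi$ transfers to a representation $\pi^B$ of $B^\times$.

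Choose a tame datum as in Lemma 6. If $d$ is odd, take $f_{v_0}$ to be a pseudo-coefficient of $\pi_{v_0}$. On $B_{v_0}^\times$ we replace it by the conjugate character of $\pi^B_{v_0}$, giving $B_{v_0}^\times/F_{v_0}^\times$ volume $1$. The trace is still $1$ and the elliptic orbital integrals change sign. The split regular orbital integrals of $f_{v_0}$ vanish. We keep the notation $f^p$.

### 6.1. Overconvergent forms

We recall the construction of [Bu] in our normalisation. Put $I=\prod I_\mathfrak p$ and $K=K^pI$, where $K^p$ is maximal outside $S$ and $f^p$ is $K^p$-biinvariant. Shrink $K^p$ at $S$ so that $B^\times/F^\times$ acts freely on $B_f^\times/\mathbb A_f^\times K$.

Let $\mathcal A$ be the Banach algebra of rigid functions on the polydisc $\{(z_\tau):\|z_\tau\|\le p^{-l}\}$. Consider the monoid of $g\in B_f^\times$ whose component $g_p=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is, up to $F_p^\times$, integral with $p^l\mid c$ and $d$ a unit. Let $w\in\{0,1\}$ be the parity of the weights. Put
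$$z\cdot g=\frac{az+c}{bz+d},\qquad\vartheta(g)=\mu\Big(\frac{\det g_p}d\Big)\mu'(d)\Big|\frac{\det g_p}{d^2}\Big|^{-1/2},$$
$$j(g,z)=|\mathrm{Nrd}\,g|^{w/2}\,\vartheta(g)^{-1}\prod_\tau(b_\tau z_\tau+d_\tau)^{k_\tau-2}(\det g_p)_\tau^{(w+2-k_\tau)/2}.$$
The monoid acts on $\mathcal A$ by $(gH)(z)=j(g,z)H(z\cdot g)$. It acts on functions $\phi:B^\times\backslash B_f^\times\to\mathcal A$ by $(g\phi)(x)=g(\phi(xg))$.

Let $M$ be the space of $\phi$ that are fixed by $KF_p^\times$ and on which the prime-to-$p$ centre acts by $\omega$. It is a finite sum of copies of $\mathcal A$, indexed by $B^\times\backslash B_f^\times/\mathbb A_f^\times K$. It carries the commuting operators
$$U_\mathfrak p=\sum_{b\bmod\mathfrak p}n(b)[\varpi_\mathfrak p].$$
The operator $U_p=\prod U_\mathfrak p^{v_\mathfrak p(p)}$ is compact. We use the Riesz theory and the continuity of the trace from [Se].

Let $M^{cl}$ consist of the forms with values in polynomials of degree at most $k_\tau-2$ in each $z_\tau$. These are the classical forms of weight $k$ and $I$-type $\mu\otimes\mu'$. On them, $g$ acts as $\vartheta(g)^{-1}$ times right translation. By Proposition 5(iv), we may assume that $f^S$ kills all constituents of $M^{cl}$ other than $\pi^B$.

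The non-zero eigenvalues of $U_\mathfrak p$ on $\pi_\mathfrak p$ are read off from the Jacquet module. They are $1$, with multiplicity one, and possibly $\beta_\mathfrak p$.

Since $\|j([p],0)\|=p^{h/2}$, the norm of $U_p$ on $M/M^{cl}$ is at most $p^{h/2-(k_0-1)}<1$. So there is a Hecke-stable decomposition $M=M_\pi\oplus M'$, where $M_\pi\cong(\pi_f^{B,p})^{K^p}$ and every $U_\mathfrak p$ is $1$ on $M_\pi$. If $e_\pi$ is the projector onto $M_\pi$, then
$$f^pU_p^N\longrightarrow f^pe_\pi\quad\text{in operator norm},\qquad\operatorname{Tr}(f^pe_\pi)=1.\tag{8}$$

### 6.2. The first-order deformation

Let $R=\mathbb C_p[y_\mathfrak q:\mathfrak q\in P]/(y)^2$. Consider the additive cocycles
$$\ell_\mathfrak q(g,z)=\sum_{\tau\mid\mathfrak q}\log_p\frac{(\det g_p)_\tau}{(b_\tau z_\tau+d_\tau)^2}.$$
Multiplying $j$ by $1+\sum y_\mathfrak q\ell_\mathfrak q$ defines a deformation $M_R$ of $M$. This replaces $k_\tau$ by $k_\tau-2y_\mathfrak q$ for $\tau\mid\mathfrak q$, and fixes the central character.

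By freeness, there are functions $\zeta_\mathfrak q:B^\times\backslash B_f^\times/\mathbb A_f^\times\to\mathcal A$ such that
$$\tilde\ell_\mathfrak q(x,z;g):=\ell_\mathfrak q(g,z)+\zeta_\mathfrak q(xg)(z\cdot g)-\zeta_\mathfrak q(x)(z)$$
vanishes for $g\in K$. Indeed, put $\zeta_\mathfrak q=0$ on double coset representatives and extend it by this rule. Multiplication by $1+\sum y_\mathfrak q\zeta_\mathfrak q$ identifies $M\otimes R$ with $M_R$. The operator $U_\mathfrak p$ becomes $U_\mathfrak p+\sum_\mathfrak q y_\mathfrak qD_{\mathfrak{qp}}$, where
$$(D_{\mathfrak{qp}}\phi)(x)(z)=\sum_{g=n(b)[\varpi_\mathfrak p]}\tilde\ell_\mathfrak q(x,z;g)\,(g\phi)(x)(z).\tag{9}$$

The decomposition $M_\pi\oplus M'$ is defined by generalised eigenspaces, so it lifts to $M_R$. The Hecke algebra of level $K^p$ acts irreducibly on $M_\pi$. By Nakayama's lemma it generates all $R$-endomorphisms of the lift. So $U_\mathfrak p$ acts on the lift by a scalar $1+\sum_\mathfrak q a_{\mathfrak{qp}}y_\mathfrak q$. The precise definition of the $\mathcal L$-invariant is
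$$\mathcal L(\pi)=\det(a_{\mathfrak{qp}})\Big/\prod_\mathfrak p\deg\mathfrak p.$$

The next lemma is an elementary form of the invariance of traces in Hochschild homology. We use it twice.

**Lemma 7.** *Let $U_1,\dots,U_e$ be commuting bounded operators. Let $D_{ji}$ be bounded operators with $[U_i,D_{ji'}]=[U_{i'},D_{ji}]$. Put*
$$\mathfrak D=\sum_{\sigma\in S_e}\operatorname{sgn}(\sigma)\,D_{1\sigma(1)}\cdots D_{e\sigma(e)}.$$
*Let $A$ be compact and commute with every $U_i$. Then $\operatorname{Tr}(\mathfrak DA)$ is unchanged when $D_{ji}$ is replaced by $D_{ji}+[U_i,C_j]$, for any bounded $C_j$.*

*Proof.* Adjoin anticommuting variables $\epsilon_1,\dots,\epsilon_e$. The graded commutator $\partial$ with $\sum U_i\epsilon_i$ is a derivation of square zero. The elements $c_j=\sum_iD_{ji}\epsilon_i$ are cocycles, and $c_1\cdots c_e=\mathfrak D\,\epsilon_1\cdots\epsilon_e$.

Changing each $c_j$ by $\partial C_j$ changes this product by a coboundary. So $\mathfrak D$ changes by a sum of commutators $[U_i,Y_i]$, and $\operatorname{Tr}([U_i,Y_i]A)=0$. ∎

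Number the primes in $P$. The operators (9) satisfy the hypothesis of Lemma 7, because the deformed $U_\mathfrak p$ commute. Put
$$A_N=f^p\prod_\mathfrak pU_\mathfrak p^{v_\mathfrak p(p^N)-1}(\alpha_{0,\mathfrak p}+\alpha_{1,\mathfrak p}U_\mathfrak p).$$
By (8), $A_N\to f^pe_\pi$. Conjugating by a suitable $1+\sum y_jC_j$ makes the lifted projector constant. After this change, $D_{\mathfrak{qp}}$ preserves $M_\pi$ and acts on it by $a_{\mathfrak{qp}}$. Lemma 7 therefore gives
$$\lim_{N\to\infty}\operatorname{Tr}(\mathfrak DA_N)=\det(a_{\mathfrak{qp}}).\tag{10}$$

### 6.3. The geometric side

Suppose $v_\mathfrak p(\xi)>0$ for all $\mathfrak p$. Let $\rho,\rho'\in F_p$ be the roots of $x^2-x+\xi$, with $\rho$ a unit, and put $\lambda=\rho'/\rho$.

**Proposition 8.** *For large $N$,*
$$\operatorname{Tr}(\mathfrak DA_N)=\prod_\mathfrak p\deg\mathfrak p\cdot\sum_\xi\frac{\mathcal L(\eta_\xi)\,t_N(\xi)}{\prod_\tau(1-\lambda_\tau^{k_\tau-1})}.$$

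*Proof.* Fix $n\in\mathbb Z^P$ with all $n_\mathfrak p$ large. We compute the trace of $\mathfrak D\,f^p\prod U_\mathfrak p^{n_\mathfrak p-1}$.

*Step 1: fixed points.* Multiply the coset representatives $n(b)[\varpi_\mathfrak p]$ in any fixed order, using $n_\mathfrak p$ factors at $\mathfrak p$. Each coset in $I[\varpi^n]I/I$ occurs exactly once. By (9), our operator therefore sends $\phi$ to
$$\sum_g\operatorname{vol}(\bar K^p)\,f^p(g^p)\,\Xi(x,z;g)\,(g\phi)(x)(z).$$
Here $g^p$ runs modulo $K^p$ and the centre, and $g_p$ runs over $I[\varpi^n]I/I$. The factor $\Xi$ is
$$\Xi(x,z;g)=\sum_\sigma\operatorname{sgn}(\sigma)\prod_{j=1}^e\tilde\ell_j\big(xg_1\cdots g_{j-1},\,z\cdot g_1\cdots g_{j-1};\,g_j\big),$$
where $g_1,\dots,g_e$ are the first $e$ factors of $g_p$, taken at the primes $\sigma(1),\dots,\sigma(e)$.

The diagonal blocks correspond to $g=x^{-1}\gamma x$ with $\gamma\in B^\times/F^\times$. By freeness, the trace is a sum over conjugacy classes of $\gamma$, and then over $x$ modulo the centraliser of $\gamma$ on the left and $\mathbb A_f^\times K$ on the right.

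Every element of $I[\varpi^n]I$ is $I$-conjugate to a diagonal matrix. Indeed, it contracts $p^l\mathcal O_p$, and moving its fixed point to $0$ makes it upper triangular. Its diagonal entries then differ by a unit, so an integral unipotent matrix diagonalises it.

So a contributing $\gamma$ can be normalised to have trace $1$ and norm $\xi$, with $v_\mathfrak p(\xi)=n_\mathfrak p$. Its centraliser is $E^\times$, where $E=E_\xi$. Choose $x_0\in G(F_p)$ with $x_0^{-1}\gamma x_0=\operatorname{diag}(\rho',\rho)$. Modulo the centre and $I$, the possible $x_p$ are exactly the $x_0[t]$ with $t\in F_p^\times/\mathcal O_p^\times=\mathbb Z^P$. Thus the class of $\gamma$ contributes a sum over
$$Y=E^\times\backslash\big(B_f^{p\times}/\mathbb A_f^{p\times}K^p\times\mathbb Z^P\big).$$
Here $a\in E^\times$ multiplies $t$ by $a/\bar a$, with $E$ embedded in $F_p$ by $\gamma\mapsto\rho'$.

At $x=(x^p,x_0[t])$, the element $g=x^{-1}\gamma x$ acts on the polydisc by $z\mapsto\lambda z$. Its block is triangular in the monomial basis, with trace
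$$\operatorname{vol}(\bar K^p)\,f^p(g^p)\,\Xi(x,0;g)\,\frac{j(g,0)}{\prod_\tau(1-\lambda_\tau)}.\tag{11}$$
Since $\rho\equiv1\bmod p^l$, the product formula gives
$$j(g,0)=\prod_\mathfrak p|\xi|_\mathfrak p^{1/2}\mu_\mathfrak p(\xi)^{-1}\prod_\tau\xi_\tau^{1-k_\tau/2}\rho_\tau^{k_\tau-2}.$$

*Step 2: the average of $\Xi$ is Gross's regulator.* The group $\mathbb Z^P$ acts on $Y$ by translation. Every factor of (11) except $\Xi$ is constant on orbits.

Fix $x^p$. If $a\in E^\times$ fixes its class, then $a/\bar a$ is a $p$-unit. Conversely, some power of any $p$-unit fixes the class. So the orbit is $\mathbb Z^P/\Lambda_0$, where the finite index subgroup $\Lambda_0$ consists of the vectors $(v_\mathfrak p(a/\bar a))_\mathfrak p$ for such $a$. Define
$$H_j(t)=\ell_j(t)+\zeta_j(x^p,x_0[t])(0).$$
Since $\tilde\ell_j$ vanishes on $K$, this is a function on $\mathbb Z^P$. Since $\zeta_j$ is invariant under $B^\times$ and the centre,
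$$H_j(t\,a/\bar a)=H_j(t)+\ell_j(a/\bar a).$$
Hence $H_j=L_j+H_j'$, where $H'_j$ is $\Lambda_0$-periodic and $L_j$ is the linear form with $L_j(v(x))=\ell_j(x)$ for all minus $p$-units $x$. If $\mathbf e_i$ is the standard basis of $\mathbb Z^P$, then
$$\det(L_j(\mathbf e_i))=\mathcal L(\eta_\xi)\prod_\mathfrak p\deg\mathfrak p.$$

At our fixed points $g_p$ is diagonal, so its factors are $g_j=[\varpi_{\sigma(j)}]$. Moreover
$$\tilde\ell_j(x,0;[\varpi_i])=H_j(t\varpi_i)-H_j(t).$$
Let $S_i$ be the shift by $\mathbf e_i$. The commutators $[S_i,H_j]$ act on the finite-dimensional space of functions on $\mathbb Z^P/\Lambda_0$, and they satisfy the hypothesis of Lemma 7. Their alternating product is $\Xi\cdot S_1\cdots S_e$.

Apply Lemma 7 with $A=(S_1\cdots S_e)^{-1}$ and $C_j=-H'_j$. This replaces $[S_i,H_j]$ by $L_j(\mathbf e_i)S_i$, and gives
$$\sum_{\mathbb Z^P/\Lambda_0}\Xi=[\mathbb Z^P:\Lambda_0]\,\det(L_j(\mathbf e_i)).$$
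So, in summing (11) over $Y$, we may replace $\Xi$ by the constant $\mathcal L(\eta_\xi)\prod\deg\mathfrak p$.

*Step 3: comparison with $t_N(\xi)$.* At $\mathfrak p$, the Weyl integration formula shows that $da\,d^\times c$ is the quotient of our Haar measure by the measure $d^\times\lambda$ on the split torus. If instead the units of this torus have volume $1$, the orbital integral is $\operatorname{vol}(\mathcal O_\mathfrak p^\times)\varphi_{N,\mathfrak p}(\xi)$.

At $\tau$ the orbital integral is $-\xi_\tau^{1-k_\tau/2}Q_{k_\tau,1}(\xi_\tau)$. The signs at the ramified places of $B$ have product $1$, and $t_N(\xi)=0$ unless $E_\xi$ embeds in $B$. When it does embed, unfolding gives
$$t_N(\xi)=\Big(\sum_Y\operatorname{vol}(\bar K^p)f^p(g^p)\Big)\prod_\mathfrak p\operatorname{vol}(\mathcal O_\mathfrak p^\times)\varphi_{N,\mathfrak p}(\xi)\prod_\tau\xi_\tau^{1-k_\tau/2}Q_{k_\tau,1}(\xi_\tau).$$
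Finally,
$$Q_{k,1}(\xi)=\rho^{k-2}\,\frac{1-\lambda^{k-1}}{1-\lambda}.$$
Summing (11) over $Y$, over $\xi$, and over $n$ with the coefficients in $A_N$ gives the proposition. ∎

## 7. Proof of Theorem B and the corollaries

**Case (a).** Use the tame datum of §6. By Lemma 1, every term of (5) vanishes to order at least $e$ at $s=1$. By Lemmas 1 and 6, the coefficient of $(s-1)^e$ in the term $\xi$ is
$$R_\pi(1)\,\Lambda^*\,\mathcal L(\eta_\xi)\,t_N(\xi).$$
We have $R_\pi(1)\ne0$ and $\Delta(1)\ne0$. So (7) shows that $L_p$ vanishes to order at least $e$, and that its coefficient of $(s-1)^e$ is
$$\Lambda^*\lim_{m\to\infty}\sum_\xi\mathcal L(\eta_\xi)\,t_N(\xi).$$

By (6) and Cauchy's estimate, $\|\mathcal L(\eta_\xi)t_N(\xi)\|=O(p^{hm})$. Also $\|\lambda_\tau\|\le p^{-2m}$. Inserting the denominators of Proposition 8 therefore changes the sum by $O(p^{(h-2k_0+2)m})$, which tends to $0$. By Proposition 8 and (10), the limit is $\mathcal L(\pi)$. This proves the theorem in case (a).

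**Case (b).** We may assume that (a) fails, so $d$ is odd. Choose $F'/F$ and $\nu\ne1$ as in §2. Since $F'$ is ramified at $v_1$, we have $\Gamma_{F'}=\Gamma_F$.

Let $\pi'$ be the base change of $\pi$ to $F'$ [La], refined by the characters $\mu_\mathfrak p\circ N_{F'/F}$. It is cuspidal, because a representation induced from a totally real extension has no discrete series at infinity. It has the same $e$ and $k_0$, and $h(\pi')=2h<k_0-1$. So case (a) applies to $\pi'$.

We define $\mathcal L(\pi)=\mathcal L(\pi')$. This agrees with the formula in §1.2, because base change squares $a_\mathfrak p$ and doubles $\deg\mathfrak p$. The theorem shows that the value does not depend on the choices made.

By inductivity of $L$-factors and $\gamma$-factors, there is a constant $c\ne0$ such that
$$\Lambda_{\pi'}(s,\chi\circ N_{F'/F})=c\,\Lambda(s,\chi)\Lambda(s,\nu\chi)$$
for all $s$ and $\chi$. The function $\Delta^2(L_{p,\pi'}-cL_pL_{p,\nu})$ has order $2h$ and vanishes on every $\mathcal X_m\setminus\mathcal X_1$. By Lemma 2, applied with $2h$ in place of $h$, it is zero.

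The pair $(1,1)$ is admissible for $\nu$, so $L_{p,\nu}$ takes the value $\Lambda(1,\nu)$ at $s=1$. Also $\Lambda^*_{\pi'}=c\,\Lambda^*\Lambda(1,\nu)$, which shows that $\Lambda(1,\nu)\ne0$. Dividing the formula for $\pi'$ by $cL_{p,\nu}(s)$ gives the formula for $\pi$. ∎

**Proof of Corollary C.** Apply the functional equation of $L(s,\operatorname{Ad}\pi\otimes\chi)$ [GJ], with $\chi=\chi_{\varepsilon,r}$. Multiplied by the local $\gamma$-factors, the factors of $\mathcal E_1\mathcal E_2$ become
$$(-1)^{k_\tau-1}(-2\pi i)^{r-1}\Gamma(k_\tau-r)\ \text{ at }\tau,\qquad(\chi_\mathfrak p\delta_\mathfrak p)(-1)\,\gamma(1-r,\chi_\mathfrak p^{-1}\delta_\mathfrak p)^{-1}\ \text{ at }\mathfrak p.$$
Since $\prod\chi_\mathfrak p(-1)=(-1)^{d(r-1)}$, we obtain
$$\Lambda(r,\chi)=c\,\theta(N\mathfrak c)\,\Lambda^-(1-r,\chi^{-1})$$
for a fixed $c\ne0$ and a fixed ideal $\mathfrak c$ prime to $p$. In the same way, $\Lambda(s,1)/\Lambda^-(1-s,1)\to c$ as $s\to1$. So $L_p^-(\theta^{-1})=L_p(\theta)/(c\,\theta(N\mathfrak c))$, and the claim follows from Theorem B. ∎

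**Proof of Corollary D.** Here $h=0$, so Theorem B applies. We compute the Jacobian as in Greenberg–Stevens [GS] and Hida [H2], working over $F'$ if necessary.

By [H1], the nearly ordinary deformation carries a Galois representation that is triangular at each $\mathfrak p$. In the direction $y_\mathfrak q$, the ratio of its diagonal characters moves by a non-zero multiple of the homomorphism $1_{\mathfrak p=\mathfrak q}\,\ell_\mathfrak p-a_{\mathfrak{qp}}v_\mathfrak p$ of $F_\mathfrak p^\times$. The extension class is the Kummer class of $Q_\mathfrak p$. Since this class deforms, local Tate duality shows that the homomorphism kills $Q_\mathfrak p$.

So $(a_{\mathfrak{qp}})$ is diagonal and $\mathcal L(\pi)$ is the stated product. Each $Q_\mathfrak p\in\mathbb Q_p$ is transcendental [BDGP], so $\log_pQ_\mathfrak p\ne0$. ∎

## References

* [AL] A. Arlandini, D. Loeffler, *On the factorisation of the p-adic Rankin–Selberg L-function in the supersingular case*, preprint (2021).
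* [Ar] J. Arthur, *A Paley–Wiener theorem for real reductive groups*, Acta Math. 150 (1983).
* [BDGP] K. Barré-Sirieix, G. Diaz, F. Gramain, G. Philibert, *Une preuve de la conjecture de Mahler–Manin*, Invent. Math. 124 (1996).
* [Be] D. Benois, *A generalization of Greenberg's L-invariant*, Amer. J. Math. 133 (2011).
* [BGW] D. Barrera Salazar, A. Graham, C. Williams, *Local-global compatibility and the exceptional zero conjecture for GL(3)*, arXiv:2508.10225.
* [Bu] K. Buzzard, *Eigenvarieties*, in *L-functions and Galois representations* (2007).
* [CD] P. Charollois, S. Dasgupta, *Integral Eisenstein cocycles on GL_n, I*, Camb. J. Math. 2 (2014).
* [ClD] L. Clozel, P. Delorme, *Le théorème de Paley–Wiener invariant pour les groupes de Lie réductifs II*, Ann. Sci. ÉNS 23 (1990).
* [Da] S. Dasgupta, *Factorization of p-adic Rankin L-series*, Invent. Math. 205 (2016).
* [DKV] S. Dasgupta, M. Kakde, K. Ventullo, *On the Gross–Stark conjecture*, Ann. of Math. 188 (2018).
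* [DR] P. Deligne, K. Ribet, *Values of abelian L-functions at negative integers over totally real fields*, Invent. Math. 59 (1980).
* [GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ÉNS 11 (1978).
* [Gr] R. Greenberg, *Trivial zeros of p-adic L-functions*, Contemp. Math. 165 (1994).
* [GS] R. Greenberg, G. Stevens, *p-adic L-functions and p-adic periods of modular forms*, Invent. Math. 111 (1993).
* [H1] H. Hida, *Nearly ordinary Hecke algebras and Galois representations of several variables*, in *Algebraic analysis, geometry, and number theory* (1989).
* [H2] H. Hida, *L-invariants of Tate curves*, Pure Appl. Math. Q. 5 (2009).
* [HJ] R. Harron, A. Jorza, *On symmetric power L-invariants of Iwahori level Hilbert modular forms*, arXiv:1310.6244.
* [J] H. Jacquet, *Automorphic forms on GL(2), II*, Lecture Notes in Math. 278.
* [JL] H. Jacquet, R. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114.
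* [JZ] H. Jacquet, D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. AMS 300 (1987).
* [La] R. Langlands, *Base change for GL(2)*, Ann. of Math. Studies 96.
* [LV] E. Lindenstrauss, A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, GAFA 17 (2007).
* [R1] G. Rosso, *Derivative of symmetric square p-adic L-functions via pull-back formula*, arXiv:1401.1431.
* [R2] G. Rosso, *A formula for the derivative of the p-adic L-function of the symmetric square of a finite slope modular form*, arXiv:1310.6583.
* [R3] G. Rosso, *Derivative at s = 1 of the p-adic L-function of the symmetric square of a Hilbert modular form*, arXiv:1306.4935.
* [Se] J.-P. Serre, *Endomorphismes complètement continus des espaces de Banach p-adiques*, Publ. IHÉS 12 (1962).
* [Sp] M. Spiess, *Shintani cocycles and the order of vanishing of p-adic Hecke L-series at s = 0*, Math. Ann. 359 (2014).
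* [ST] S. Sugiyama, M. Tsuzuki, *An explicit trace formula of Jacquet–Zagier type for Hilbert modular forms*, arXiv:1710.02789.
* [Z] D. Zagier, *Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields*, Lecture Notes in Math. 627.
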